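\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{hypothesis}{Hypothesis}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\sR{{}^*\mathbb R}
\def\E{\mathbb E}
\def\cO{\mathcal O}
\def\cT{\mathcal T}
\def\cU{\mathcal U}
\def\cG{\mathcal G}
\def\cF{\mathcal F}
\def\cE{\mathcal E}
\def\cN{\mathcal N}
\def\cL{\mathcal L}
\def\bff{\mathbf f}
\def\be{\mathbf e}
\def\bb{\mathbf b}
\def\bz{\mathbf z}
\def\bP{\mathbf P}
\def\eps{\varepsilon}
\def\one{\mathbf 1}
\newcommand{\norm}[1]{\|#1\|}

\begin{document}

\title{On Implicitly Oscillatory Multilinear Integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

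\subsection{Formulation of the main result}
Fix integers $d,n\ge2$, a connected open set $U\subset\R^d$, and $C^\infty$
functions $\varphi_1,\dots,\varphi_n:U\to\R$. To each $\eta\in C^1_0(U)$
associate the $n$-linear functional
\[ \cT_\eta(\bff)=\int_{\R^d}\prod_{j=1}^n (f_j\circ\varphi_j)(x)\,\eta(x)\,dx .\]
We ask when $\cT_\eta$ is controlled by Sobolev norms of negative order.
For real analytic data, the answer is the following condition.

\begin{hypothesis}[Main hypothesis]\label{hyp:main}
Each $\varphi_j$ is real analytic and nonconstant. If real analytic functions
$F_j$ satisfy $\sum_j F_j\circ\varphi_j\equiv0$ in a nonempty connected open set
$\Omega\subset U$, then each $F_j$ is constant on $\varphi_j(\Omega)$.
\end{hypothesis}

There is a counterpart for smooth data. The derivatives
$\partial^\alpha\sum_j(F_j\circ\varphi_j)(x)$ with $1\le|\alpha|\le k$ depend
linearly on the $nk$ numbers $F_j^{(q)}(\varphi_j(x))$ with $1\le q\le k$.
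Call this linear mapping $J_k(x)$, and put $s_k(x)=\min_{|u|=1}|J_k(x)u|$.

\begin{hypothesis}[Finite type]\label{hyp:finite}
There exists $N$ such that for each compact $K\subset U$ there are $c,C>0$ with
$|\{x\in K:s_N(x)<\delta\}|\le C\delta^c$ for all $\delta>0$.
\end{hypothesis}

Let $W^{p,\sigma}$ be the Sobolev space of order $\sigma$ based on $L^p(\R)$.

\begin{theorem}\label{thm:main}
Assume Hypothesis~\ref{hyp:main} or Hypothesis~\ref{hyp:finite}, and let
$K\subset U$ be compact. There exists $p_0\in[1,\infty)$ such that
\begin{equation}\label{trivial}
\int_K\prod_j|f_j\circ\varphi_j|\le C\prod_j\norm{f_j}_{L^{p_0}} .
\end{equation}
For any such $p_0$ and any $p\in(p_0,\infty)$ there exist $\sigma<0$ and
$C<\infty$ such that
\begin{equation}\label{main}
|\cT_\eta(\bff)|\le C\norm{\eta}_{C^1}\prod_{j=1}^n\norm{f_j}_{W^{p,\sigma}}
\end{equation}
for all $f_j\in L^p(\R)$ and all $\eta$ supported in $K$.
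If the gradients $\nabla\varphi_j$ are pairwise linearly independent at each
point of $K$, then \eqref{main} holds for every $p\in(n/2,\infty)$.
\end{theorem}

\subsection{Hypotheses, and comments on them}
For nonconstant real analytic $\varphi_j$, Hypothesis~\ref{hyp:main} is also
necessary for \eqref{main} to hold for every $\eta$. As observed in \cite{quad},
a relation $\sum F_j\circ\varphi_j\equiv0$ produces counterexamples by
localizing the functions $e^{i\lambda F_j}$. Thus \emph{the smoothing inequality
holds if and only if the web defined by the $\varphi_j$ has no abelian relation.}
When $d=2$ the range $p>n/2$ cannot be enlarged, as indicator functions of short
intervals show.

For $n=3$ and $d=2$, an inequality \eqref{main} was found by Bourgain
\cite{bourgain} in a special case, by Christ \cite{tri} for transverse analytic
data, and by Christ and Zhou \cite{CZ} without transversality. The qualitative
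version goes back to Joly, M\'etivier, and Rauch \cite{JMR}.
The closest earlier result is that of Christ \cite{quad}, who treated $n=4$ and
$d=2$ under Hypothesis~\ref{hyp:main}, transversality, and three auxiliary
hypotheses. He expressed the belief that Hypothesis~\ref{hyp:main} alone should
suffice. Theorem~\ref{thm:main} confirms this, and does so for all $n$ and $d$.
For $n\ge5$, the earlier smoothing inequalities known to us concern polynomial
configurations $x,x+P_1(t),\dots,x+P_{n-1}(t)$ and their higher-dimensional
analogues; see \cite{KMPW}, \cite{KMPWW}, and \cite{BK}.

It is also suggested in \cite{quad} that $C^{N+1}$ data with $s_N$ bounded below
should suffice. We obtain this for $C^\infty$ data only. Our proof uses
compactness and yields no explicit value of $\sigma$.

As in \cite{quad}, the problem is reduced to a bound for sublevel sets of
$\sum_j(\xi_j\circ\varphi_j)\,d\varphi_j$. The reduction, in \S\ref{sec:reduction},
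uses Gowers norms \cite{gowers} and the degree lowering method of Peluse
\cite{peluse} and of Peluse and Prendiville \cite{PP}, with a separate scale for
each degree. The sublevel set bound was proved for three terms in \cite{sublevel},
under an auxiliary hypothesis. Its proof for $n$ terms occupies
\S\S\ref{sec:forms}--\ref{sec:algebra}. We organize the high order differences of an
approximate solution into modules of approximately multiadditive functions, and
then show by algebra that they vanish. These modules are reminiscent of the
symbols of Green, Tao, and Ziegler \cite{GTZ}, but no inverse theorem beyond
$U^2$ is used. The algebra is guided by the theory of functional equations, in
which additive functions are resolved into field embeddings and derivations;
see for instance \cite{GKV}.

\section{Parameters and conventions}\label{sec:conventions}

\subsection{Large sets}
Each power bound will be proved by contradiction. Its failure supplies a
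sequence of counterexamples, with a parameter tending to $0$, and we pass to the
ultraproduct along a nonprincipal ultrafilter. The parameter becomes an
infinitesimal $\eps\in\sR$. Sets and functions are \emph{internal}, that is,
ultraproducts of Borel sets and functions. Exponents and numbers of variables
are ordinary real numbers and integers. Define the ring
\[ \cO=\{t\in\sR: |t|\le\eps^{-c}\text{ for every real }c>0\}.\]
A \emph{unit} is an invertible element of $\cO$; an example is $\log(1/\eps)$.
An internal subset of $\cO^k$ is \emph{large} if its Lebesgue measure is a unit.
We use four facts constantly.

(U) \emph{Uniformity.} The supremum of an internal subset of $\cO$ lies in $\cO$.
Suppose that for each value of a parameter in an internal set, some relation
holds on a large set up to an error in $\cO$. The best bounds are internal
functions of the parameter, so the same bounds work for all its values.
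Witnessing functions can be chosen to depend measurably on the parameter, since
they can be replaced by step functions with rational data.

(F) \emph{Fubini.} A large set has a large set of large fibers. Conversely, an
internal set with large fibers over a large set is large. Thus we may
\emph{fix} variables, and \emph{adjoin} new ones.

(C) \emph{Cauchy--Schwarz.} A \emph{box} in the variables $t_1,\dots,t_l$ is a set
$\prod_i\{t_i,t_i'\}$, any other variables being held constant. The \emph{box
difference} of a function is its alternating sum over the corners. A large set
$Z$ contains a large set of boxes. Hence $Z$ has a large subset each of whose
points is a corner of a large set of boxes contained in $Z$.

(P) \emph{Pullback.} An internal mapping is \emph{nonsingular} if it pushes
Lebesgue measure on any large set $Z$ forward to a measure whose density takes
values in $\cO$. A point is \emph{popular} if this density there exceeds a fixed
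and sufficiently small unit. The popular points form a large set, and any large
set of them has large preimage in $Z$. Therefore a property that can be achieved
on a large subset of every large set is inherited under pullback by nonsingular
mappings.

\subsection{The finite type condition}
The next lemma allows us to assume Hypothesis~\ref{hyp:finite} from now on.
The connection used in its proof is classical in web geometry \cite{henaut}.

\begin{lemma}
Hypothesis~\ref{hyp:main} implies Hypothesis~\ref{hyp:finite}.
\end{lemma}

\begin{proof}
If $d\varphi_i\wedge d\varphi_j\equiv0$ for some $i\ne j$, then locally $\varphi_i$
is a function of $\varphi_j$, which is forbidden. At generic points the
differentials are thus pairwise independent, so the powers $(d\varphi_j)^k$ are
linearly independent for $k\ge n-1$. Let $Z_k(x)=\ker J_k(x)$. Truncation
$Z_{k+1}\to Z_k$ is then injective for large $k$. Hence for some $k$ and some
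ball, $Z_{k+2}\cong Z_{k+1}\cong Z_k$ are vector bundles of equal rank.

For a section $u=(u_{j,q})$ put $(\nabla u)_{j,q}=du_{j,q}-u_{j,q+1}\,d\varphi_j$.
Differentiating the equations that define $Z_k$ shows that this is a connection
on that bundle. It is flat, because
$d(\nabla u)_{j,q}+(\nabla u)_{j,q+1}\wedge d\varphi_j=0$.
A horizontal section has $u_{j,q}=F_j^{(q)}\circ\varphi_j$ locally, with
$\sum F_j\circ\varphi_j$ constant, and so it vanishes. Thus $Z_k=0$, and some
maximal minor of $J_k$ is a real analytic function that is not identically zero.
That function satisfies a power sublevel set bound, and its absolute value is
$O(s_k)$ on compact sets.
\end{proof}

Testing $J_N$ on jets with only top order entries gives
$|\sum_j u_j(d\varphi_j)^N|\gtrsim s_N|u|$. So at a point $x\in{}^*K$ where $s_N$
is a unit, $|d\varphi_j|$ and $|d\varphi_i\wedge d\varphi_j|$ $(i\neq j)$ are units,
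and there is $v\in\cO^d$ with every $d\varphi_j(x)v$ a unit. Contracting with
$v$ gives the same independence for the higher powers $(d\varphi_j)^k$. Since $J_k$
is block triangular, $s_k(x)$ is a unit for every $k\ge N$.

Separating the points where $s_N$ is small from the others also gives a real
$\kappa>0$ such that
\begin{equation}\label{preimage}
|K\cap\varphi_j^{-1}(S)|\le C|S|^\kappa\qquad\text{for all measurable } S\subset\R.
\end{equation}

\section{Reduction to a sublevel set inequality}\label{sec:reduction}

For functions $\xi_j:\R\to\R$ define
\[ S(\xi,\eps)=\Big\{x\in K:\Big|\sum_j(\xi_j\circ\varphi_j)(x)\,d\varphi_j(x)\Big|\le\eps
\ \text{ and }\ \max_j|\xi_j\circ\varphi_j(x)|\ge1\Big\}.\]

\begin{proposition}\label{prop:sublevel}
For every compact $K\subset U$ and $A<\infty$ there exist $c,C>0$ such that
$|S(\xi,\eps)|\le C\eps^c$ whenever each $\xi_j$ is a step function with at most
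$\eps^{-A}$ pieces and $|\xi_j|\le\eps^{-A}$.
\end{proposition}

We assume this proposition for the rest of the section.

\subsection{An inductive statement}
Given $\lambda,\theta,c$, call $f:\R\to\mathbb C$ \emph{regular} if $|f|\le1$ and
$\R$ is a union of at most $\lambda^{1-\theta}$ intervals, on each of which $f$ has
Lipschitz constant $\le\lambda^{1+c}$. Call a regular function a \emph{monomial} if
on each of these intervals it has the form $ae^{2\pi i\xi y}$ with
$|\xi|\le\lambda^{1+c}$. A monomial is \emph{high} if $|\xi|\ge\lambda^{1-c}$
whenever $a\ne0$. For $0\le m\le n-1$ consider the following statement.

\medskip\noindent $\bP(m)$:
\emph{For every compact $K\subset U$ and $\theta\in(0,\frac12)$ there exists $c>0$
such that $|\cT_\eta(\bff)|\le\lambda^{-c}$ under these conditions:
$\lambda\ge1/c$; $\eta$ is supported in $K$, bounded by $1$, and has Lipschitz
constant $\le\lambda^{1-\theta}$; all $f_j$ are regular; $f_{m+1},\dots,f_n$ are
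monomials; and one of these monomials is high.}

\begin{lemma}
$\bP(0)$ holds.
\end{lemma}

\begin{proof}
Take $c\le\theta/8$ and $r=\lambda^{-1+\theta/2}$. Replace $x$ by $x+rv$ in the
integral and average over $v\in[0,1]^d$. By \eqref{preimage}, up to an error that is
a negative power of $\lambda$ we may freeze $\eta$, ignore the jumps of the $f_j$,
and linearize the $\varphi_j$. With $\xi_j$ denoting the frequency of $f_j$, the
average is then $O(\lambda^{-\theta/8})$ unless
$|\sum(\xi_j\circ\varphi_j)d\varphi_j|\le\lambda^{1-3\theta/8}$.
Bound the remaining set by applying Proposition~\ref{prop:sublevel} to
$\lambda^{c-1}\xi_j$, with $\eps=\lambda^{-\theta/4}$.
\end{proof}

\subsection{Degree lowering}
Let $\eps=1/\lambda$ be infinitesimal, and fix $1\le m\le n$ and
$\theta\in(0,\frac12)$. Suppose that $|f_j|\le1$, that $f_j$ has Lipschitz constant in
$\lambda\cO$ on each of at most $\lambda^{1-\theta}$ intervals, and that $f_j$ is a
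monomial with frequencies in $\lambda\cO$ for $j>m$. Suppose that $\eta$ has values in
$\cO$ and Lipschitz constant in $\lambda^{1-\theta}\cO$, and that $|\cT_\eta(\bff)|$
is a unit.

By Hypothesis~\ref{hyp:finite} and a partition of unity, we may assume that $\eta$ is
supported in a ball whose radius is a small unit, on whose double $s_N$ is a unit.
There we have coordinates $(y,z)\in\R\times\R^{d-1}$ with $y=\varphi_m$, and all
derivatives of the change of coordinates and of its inverse lie in $\cO$. Then
\[ \cT_\eta(\bff)=\int f_mF_0,\qquad F_0(y)=\int G(y,z)\,dz,\qquad
G=\tilde\eta\prod_{j\ne m}f_j\circ\varphi_j,\]
where $\tilde\eta$ is $\eta$ times a Jacobian.

Write $\Delta_hF(y)=F(y+h)\overline{F(y)}$. With $h_i$ independent centered Gaussians
of standard deviations $H_i$, put
\[ \cU_s(F;H_1,\dots,H_s)=\E\int\Delta_{h_1}\cdots\Delta_{h_s}F(y)\,dy,\]
and write $\cU_s(F;H)$ when all $H_i=H$. Since
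$\cU_1(F;H)=\int|\widehat F(\xi)|^2e^{-2\pi^2H^2\xi^2}d\xi$, the quantity $\cU_s$ is
nonnegative and is nonincreasing in each $H_i$. Recall also that if $|b_i|\le1$ and
$b_i$ does not depend on $h_i$, then
\begin{equation}\label{box}
\Big|\E\,\Phi(h)\prod_{i=1}^kb_i(h)\Big|^{2^k}\le
\E\prod_{\omega\in\{0,1\}^k}\mathcal C^{|\omega|}\Phi(h^\omega).
\end{equation}
Here $h^0,h^1$ are independent copies of $h$, $h^\omega=(h_i^{\omega_i})_i$, and
$\mathcal C$ is complex conjugation.

\begin{lemma}\label{lem:lower}
Assume $\bP(m-1)$. Let $F=\psi*F_0$, where $\psi$ is supported in $\lambda^{-1}\cO$,
$\norm{\psi}_1\in\cO$, and $\norm{\psi'}_1\in\lambda\cO$. If $\norm{F}_2$ is a unit,
then $\cU_1(F;\lambda^{-1+\rho})$ is a unit for some real $\rho>0$.
\end{lemma}

\begin{proof}
Errors bounded by a fixed negative power of $\lambda$ can be ignored. In particular
a Gaussian of standard deviation $H$ may be treated as lying in $H\cO$. The function
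$F$ has values and support in $\cO$, and Lipschitz constant in $\lambda\cO$.

Let $H=\lambda^{-1+\rho}$ with $0<\rho<\theta$. Since $\norm F_2^2$ is a unit,
$|\cT_\eta|$ remains a unit when $f_m$ is replaced by a suitable translate of
$\overline F$. For $i\ne m$ choose vector fields with $V_i\varphi_i=0$ and
$V_i\varphi_m=1$. Replace $x$ by $x+\sum h_iV_i(x)$, average over Gaussians $h_i$
at scale $H$, freeze $\eta$, and linearize the $\varphi_j$. The errors are
$(\lambda^{1-\theta}H+\lambda H^2)\cO$. The $i$-th factor is now independent of $h_i$,
so \eqref{box} shows that $\cU_{n-1}(F;H)$ is a unit.

It therefore suffices to prove the following. If $s=k+2\ge2$ and $\cU_s(F;H)$ is a
unit, where $H=\lambda^{-1+\rho}$ and $0<\rho<\theta$, then $\cU_{s-1}(F;H')$ is a
unit for some $H'=\lambda^{-1+\rho'}$ with $0<\rho'<\rho$.
Let $c<\rho$ be furnished by $\bP(m-1)$ for a compact neighborhood of $K$, with
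$\rho/2$ in the role of $\theta$. Choose $\rho'=c/4d$. Let $h=(h_1,\dots,h_k)$ be
Gaussian at scale $H'$, and put $\Phi_h=\Delta_{h_1}\cdots\Delta_{h_k}F$. By
monotonicity, $\E\,\cU_2(\Phi_h;H)$ is a unit.

Partition $\R$ into intervals $I$ of length $RH$, with $R$ a sufficiently large unit.
Then $\E\sum_I\cU_2(\Phi_h\one_I;H)$ is a unit. Expanding the Gaussian weights in
Fourier integrals gives $\cU_2(\Phi;H)\lesssim H^{-2}\norm{\widehat\Phi}_4^4$.
Hence there is a set of \emph{good} pairs $(I,h)$, whose measure with respect to
length and probability is a unit, and there are frequencies $\phi(I,h)$, for which
\begin{equation}\label{good}
|I|^{-1}\Big|\int_I\Phi_h(y)e^{-2\pi i\phi(I,h)y}\,dy\Big|\ \text{ is a unit.}
\end{equation}
Integration by parts gives $\phi\in\lambda\cO$. Let $\chi_h$ vanish on $I$ if $(I,h)$ is
not good. Otherwise let it be the unimodular multiple of $e^{-2\pi i\phi y}$ that makes
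$\int_I\Phi_h\chi_h$ positive. Then $\E\int\Phi_h\chi_h$ is a unit.

In $\Phi_h$, express the factor $F(y+\sum h_i)$ in terms of $G$. Every other factor
omits some $h_i$. Apply \eqref{box} for each $(y,z)$. For some
$y_0\in\lambda^{-1}\cO$, we find that
\begin{equation}\label{interchange}
\E\iint X(y)\prod_\omega\mathcal C^{|\omega|}
G\Big(y-y_0+\sum_ih_i^{\omega_i},z\Big)\,dy\,dz,
\qquad X=\prod_\omega\mathcal C^{|\omega|}\chi_{h^\omega},
\end{equation}
is a unit. Split $X=X'+X''$, where $X'$ is the restriction of $X$ to those $I$ for which
$|\sum_\omega(-1)^{|\omega|}\phi(I,h^\omega)|\ge\lambda^{1-c}$. Thus $X'$ is a high monomial.

We claim that the contribution of $X'$ can be ignored. Fix $h^0,h^1$, and decompose
smoothly into $\lambda^{c/2}\cO$ balls of radius $r=\lambda^{-c/2d}$. On each ball,
each shifted function $\varphi_j$ equals $\varphi_j$ plus a constant, up to an error
in $rH'\cO$. Discarding these errors costs
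$(\lambda rH'+\lambda^{1-\theta}H')\cO$ in total, which is a negative power of $\lambda$.
The integral over a ball is then of the form $\cT$, with $X'$ in position $m$ and with a
product of translates of $f_j$ and $\overline{f_j}$ in position $j\neq m$. Those
products are regular, and are monomials for $j>m$. By $\bP(m-1)$ each ball contributes
$\lambda^{-c}\cO$. This proves the claim.

So the support of $X''$ has unit measure on average. Fixing $h^1$, we obtain a set of
good pairs of unit measure on which
$\phi(I,h)=\sum_{i=1}^k\phi_i(I,h)+O(\lambda^{1-c})$, with $\phi_i$ independent of $h_i$.
In \eqref{good} replace $y$ by $y+h_0$, and average over a Gaussian $h_0$ at scale $H'$.
Both $H'/H$ and $\lambda^{1-c}H'$ are negative powers of $\lambda$. Consequently
\[ \E_h\sum_I\int_I\Big|\E_{h_0}\Phi_h(y+h_0)\prod_{i=1}^ke^{-2\pi i\phi_i(I,h)h_0}\Big|\,dy\]
is a unit. The absolute value amounts to a factor independent of $h_0$. By \eqref{box}
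in the variables $h_0,\dots,h_k$, $\cU_{k+1}(F;H')$ is a unit.
\end{proof}

\begin{proposition}\label{prop:P}
$\bP(m)$ holds for $0\le m\le n-1$.
\end{proposition}

\begin{proof}
Suppose that $\bP(m-1)$ holds and $\bP(m)$ fails. Counterexamples with $c\to0$ place us
in the situation above, with a monomial $f_j$, $j>m$, whose frequencies are $\lambda$
times units. Let $\psi$ be an even approximate identity at scale $\varrho/\lambda$, with
$\varrho$ a small unit. Then $|\int f_mF|$ is a unit, and hence so is $\norm F_2$.
By Lemma~\ref{lem:lower}, $\cU_1(F;H)$ is a unit for some $H=\lambda^{-1+\rho}$.
But $\cU_1(F;H)=\int F_0\,(\psi*\gamma_H*\overline F)$, where $\gamma_H$ is the Gaussian
density. The function in parentheses has Lipschitz constant in $H^{-1}\cO$, so it may be
replaced by a step function with $\lambda^{1-\rho/2}$ pieces. A bounded step function is a
multiple of a monomial, so this contradicts $\bP(m-1)$.
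\end{proof}

\section{Approximately multiadditive functions}\label{sec:forms}

We begin the proof of Proposition~\ref{prop:sublevel} with two sections that do not
involve the $\varphi_j$. They concern $\sR$-valued internal functions $F(t;w)$ of
\emph{variables} $t\in\cO^l$ and of finitely many \emph{parameters} $w$ in $\cO$.
These functions are only partially defined, and a formula is always considered on the set
where all of its terms are defined.

\subsection{Pure forms}
\begin{definition}
$F$ is \emph{degenerate} on a set $Z$ if $F-\sum_{i=1}^lG_i$ takes values in $\cO$ on $Z$,
for some internal functions $G_i(t;w)$ such that $G_i$ is independent of $t_i$.
It is \emph{null} if every large subset of its domain has a large subset on which $F$ is
degenerate. We write $F\equiv F'$ if $F-F'$ is null.
\end{definition}

For $l=0$, degeneracy means that $F$ takes values in $\cO$. Sums and $\cO$-multiples of
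null functions are null. A box difference of $F$ lies in $\cO$ if $F$ is degenerate on the box.

A \emph{form} is a function whose domain contains a large set. Write $F\approx F'$ if
$F(t;w)-F'(t+u;w')$ is null, the parameters being $(u,w,w')$. A form is \emph{pure} if
$F\approx F$. With $\{\cdot\}$ denoting the fractional part, $a\{\beta t\}$ is an example.
Part (a) below is an instance of dependent random choice, as in \cite{gowers}.

\begin{lemma}\label{lem:pure}
\textup{(a)} If $F(t;w)-F'(t+u;w')$ is degenerate on some large set, then the restriction
of $F$ to some large set is pure.

\textup{(b)} A pure form that is degenerate on some large set is null.
\end{lemma}

\begin{proof}
(a) Regard the given set $Z$ as a set of pairs of points $p=(t,w)$ and $q=(t+u,w')$.
Put $Y_q=\{p:(p,q)\in Z\}$ and $c(p,p')=|\{q:p,p'\in Y_q\}|$. Then
$\int\iint_{Y_q\times Y_q}c(p,p')^{-1}\,dp\,dp'\,dq\in\cO$. So for some $q$, the set $Y=Y_q$
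is large and $\iint_{Y\times Y}c^{-1}\in\cO$. Any large subset of $Y\times Y$ has a large
subset on which $c$ is a unit. Adjoin to each such pair a point $q'=(t+u,w')$ with
$(p,q'),(p',q')\in Z$. Subtract the two relations, and fix $(u,w')$. This shows that
$F|_Y$ is pure.

(b) Given a large set of $(t,w)$, adjoin $(u,w')$ so that $(t+u,w')$ lies in the set where
$F$ is degenerate. Use $F\approx F$, and then fix $(u,w')$.
\end{proof}

Let $F$ be a form in $l$ variables. Let $P_1,\dots,P_l$ be disjoint nonempty sets of new
variables, and let $p_b$ be an $\cO$-valued function of the variables in $P_b$ and of
parameters. An \emph{instance} $F[p_1,\dots,p_l]$ is an expression
$F(a_1+p_1,\dots,a_l+p_l;w_1)$, where $a$ and $w_1$ depend only on parameters, and the
mapping from the variables and parameters to $(a+p,w_1)$ is nonsingular. It is \emph{fresh}
if $a,w_1$ are themselves newly adjoined parameters. If some $p_b$ is independent of one of
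the variables in $P_b$, then the instance is degenerate.

\begin{lemma}\label{lem:instance}
Let $F\approx F'$ be pure forms.

\textup{(a)} Any two instances $F[p]$ and $F'[p]$ satisfy $F[p]\equiv F'[p]$.

\textup{(b)} $F[p_1+p_1',p_2,\dots]\equiv F[p_1,p_2,\dots]+F[p_1',p_2,\dots]$, and likewise
in the other positions.
\end{lemma}

\begin{proof}
(a) Adjoin a fresh instance $F'(a'+p;w')$. The mapping to $(a+p,w_1,a'-a,w')$ is nonsingular.
By (P), each of the two given instances differs from the fresh one by a null function.
Subtract, and fix $(a',w')$.

(b) With fresh constants, put $s=a_1+p_1$, $s'=a_1'+p_1'$, and $z=(a_b+p_b)_{b\ge2}$.
By purity,
\[\Phi(s,z)=F(s+s',z+u;w_2)-F(s,z;w_1)\]
is null in $(s,z)$, with $(s',u,w_1,w_2)$ as parameters. Pass to a large subset on which
$\Phi$ is degenerate. By (C) we can adjoin a parameter $s_0$ such that $(s_0,z)$ lies in the
same set. Then, modulo $\cO$, $\Phi(s,z)-\Phi(s_0,z)$ is a sum of terms each of which omits
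a coordinate of $z$. Its four terms are instances of $F[p_1+p_1',\dots]$,
$-F[p_1,\dots]$, $-F[p_1',\dots]$, and a function independent of the variables in $P_1$.
Now apply (a).
\end{proof}

\subsection{Modules}
By Lemma~\ref{lem:instance}(a), $\approx$ is an equivalence relation on pure forms in $l$
variables. The classes form an abelian group $\cG_l$ under
$F(t;w)+F'(t+u;w')$. By Lemma~\ref{lem:pure}(b) we have the following criterion.
\begin{quote}
If a sum of instances $F_\nu[t_1,\dots,t_l]$ of pure forms is degenerate on some large set,
then the classes of the $F_\nu$ sum to zero. Conversely, if they sum to zero then every such
sum of instances is null.
\end{quote}

For $\kappa\in\cO$ let $\iota_0(\kappa)F=\kappa F$. For $1\le i\le l$ let $\iota_i(\kappa)F$ be a
fresh instance $F[t_1,\dots,\kappa t_i,\dots,t_l]$. By Lemma~\ref{lem:instance}, these are
$l+1$ commuting actions of the ring $\cO$ on $\cG_l$. Thus $\cG_l$ is a module over
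$R_l=\cO\otimes_{\mathbb Z}\dots\otimes_{\mathbb Z}\cO$, with factors indexed by $0,\dots,l$.
Let $I_{ab}\subset R_l$ be the ideal generated by all $\iota_a(\kappa)-\iota_b(\kappa)$.

Let $\pi$ be a partition of $\{0,\dots,k\}$ into blocks $P_0,\dots,P_l$, with $0\in P_0$.
Write $t_P=\prod_{i\in P\setminus\{0\}}t_i$, and define
\[\pi^*F=t_{P_0}\,F[t_{P_1},\dots,t_{P_l}].\]
Translating $t$ changes $t_P$ by monomials that omit a variable. So by
Lemma~\ref{lem:instance}, $\pi^*$ is a homomorphism $\cG_l\to\cG_k$, it satisfies
$\iota_i(\kappa)\pi^*=\pi^*\iota_b(\kappa)$ for $i\in P_b$, and these homomorphisms compose
as the substitutions do.

\begin{lemma}\label{lem:pi}
\textup{(a)} $\pi^*$ is injective.

\textup{(b)} Let $\pi'$ arise from $\pi$ by moving an index $h\neq0$ from a block $P_a\ne\{h\}$
to a block $P_b$. If $I_{ab}u=0$ then $\pi^*u=\pi'^*u$.
\end{lemma}

\begin{proof}
(a) Suppose that $\pi^*u=0$. Single out one variable in each of $P_1,\dots,P_l$. Take a box
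difference in all the other variables, and fix a box whose side lengths are units. The criterion
gives $\iota_0(c_0)\cdots\iota_l(c_l)u=0$, where each $c_b$ is a product of side lengths.
So $u=0$.

(b) For each fixed value $t_h=\kappa\in[0,1]$, the difference is null in the other variables,
since $\iota_a(\kappa)u=\iota_b(\kappa)u$. By (U) and (F), it is degenerate on a large set.
\end{proof}

\section{There are no derivations}\label{sec:derivations}

Here is the reason for this section. If
$\sum_j(G_j\circ\varphi_j)(d\varphi_j)^2\equiv0$ and $D$ were a derivation obeying the chain
rule, then $\xi_j(y)=G_j(y)D(y)$ would satisfy $\sum(\xi_j\circ\varphi_j)d\varphi_j=0$.
Approximate derivations must therefore be excluded.

\begin{proposition}\label{prop:reduced}
If $u\in\cG_l$ and $I_{ab}^2u=0$, then $I_{ab}u=0$.
\end{proposition}

Consequently, if a product of ideals $I_{ab}$ annihilates $u$, then so does the product in which
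each repeated factor is retained only once.

We may assume that $a=1$ and $b\in\{0,2\}$. Put $\partial_\kappa=\iota_1(\kappa)-\iota_b(\kappa)$.
Then $\partial_\kappa\partial_{\kappa'}=\sum_{\nu=1}^4\varsigma_\nu\iota_1(\lambda_\nu)\iota_b(\mu_\nu)$,
where $(\varsigma_\nu,\lambda_\nu,\mu_\nu)$ runs in order through
\[ (1,\kappa\kappa',1),\quad(-1,\kappa,\kappa'),\quad(-1,\kappa',\kappa),\quad(1,1,\kappa\kappa').\]
We first treat functions of one variable.

\begin{lemma}\label{lem:onevar}
Suppose that
\[\sum_{\nu=1}^4\varsigma_\nu\mu_\nu\,g_\nu(a_\nu+\lambda_\nu t)-G(a,\kappa,\kappa')\in\cO\]
for a large set of $(\kappa,\kappa',a,t)$. Then $g_1$ agrees modulo $\cO$ with an affine function
on a large set.
\end{lemma}

\begin{proof}
We may assume that $\kappa,\kappa'$ are units. For each $\nu$ in turn, restrict $g_\nu$ to
popular values of $a_\nu+\lambda_\nu t$, apply (C) in $a_\nu$, and subtract. This shows that
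$g_\nu(s)-g_\nu(s+u)$ is degenerate on a large set. By Lemma~\ref{lem:pure}(a) we may therefore
assume that all $g_\nu$ are pure. We may also assume that $g_1$ is bounded by some element of $\sR$.
In $\cG_1$, with $\iota=\iota_1$, the criterion gives
\begin{equation}\label{pexider}
\iota(\kappa')\big[\iota(\kappa)g_1-\kappa g_3\big]=\kappa'\big[\iota(\kappa)g_2-\kappa g_4\big]
\end{equation}
for a large set of $(\kappa,\kappa')$.

Let $\cL\subset\cG_1$ be the submodule of classes of linear functions $Dt$, $D\in\sR$. Such a
class is zero if and only if $D\in\cO$. We claim that if $\iota(\kappa')v=\kappa'v'$ for a large
set of $\kappa'$, then $v\in\cL$. Indeed, $v(a+\kappa't;w)-\kappa'v'(t;w')$ is then degenerate in $t$
on a large set, with $\kappa'$ among the parameters. By (C) there are fixed $t,t',w'$, with $t-t'$ a
unit, such that
\[ v(y+\kappa'(t-t');w)-v(y;w)-\kappa'\big(v'(t;w')-v'(t';w')\big)\in\cO\]
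for a large set of $(y,\kappa',w)$. Fixing $y$ proves the claim.

By \eqref{pexider}, $\iota(\kappa)g_1-\kappa g_3\in\cL$ for a large set of $\kappa$. Comparing with
one fixed unit in that set, we see that
\[ B=\{\kappa\in\cO:\iota(\kappa)g_1-\kappa g_1\in\cL\}\]
contains a large set. Now $B$ is a subring that is closed under inversion of units. For any
$\kappa\in\cO$, the Cauchy--Schwarz inequality provides $a,a',b,b'$ in that large set with
$b-b'=\kappa(a-a')$ and $a-a'$ a unit. Hence $B=\cO$.

By (U) there is an internal function $D$ on ${}^*[0,1]$, bounded by some element of $\sR$, such that
$\iota(\kappa)g_1-\kappa g_1$ is the class of $D(\kappa)t$. The left side is additive in $\kappa$
and vanishes at $\kappa=1$. So there is $R\in\cO$ such that $|D(1)|\le R$ and
$|D(\kappa+\kappa')-D(\kappa)-D(\kappa')|\le R$ for \emph{all} admissible $\kappa,\kappa'$.
We finish with the doubling argument of Hyers \cite{hyers}. Let $M=\sup|D|$. Then
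$|D(\kappa)|\le(M+R)/2$ for $\kappa\le\frac12$, and therefore $|D(\kappa)|\le(M+R)/2+2R$ for
$\kappa\ge\frac12$. Thus $M\le5R$. So $\iota(\kappa)g_1=\kappa g_1$ for all $\kappa\in{}^*[0,1]$,
and the claim gives $g_1\in\cL$.
\end{proof}

For $b=2$ we pass to the Fourier side in the second variable. If $g$ is defined on an internal set
$\Omega\subset\cO$, let $\mathfrak m_{g,\tau}$ be the measure
$|(\one_\Omega e^{2\pi i\tau g})^\wedge(\beta)|^2\,d\beta$ on $\sR$. Its mass is $|\Omega|$.

\begin{lemma}\label{lem:plancherel}
For finitely many such functions $g_\nu$, signs $\varsigma_\nu$, and $c_\nu\in\cO$, the following
are equivalent.

\textup{(a)} $\sum_\nu\varsigma_\nu[g_\nu(y_\nu+c_\nu r')-g_\nu(y_\nu)]\in\cO$ for a large set of $(y,r')$.

\textup{(b)} For some $R'\in\cO$ and a large set of $\tau$, the measure $\prod_\nu\mathfrak m_{g_\nu,\tau}$
assigns unit mass to the set where $|\sum_\nu\varsigma_\nu c_\nu\beta_\nu|\le R'$.
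\end{lemma}

\begin{proof}
Let $\gamma(t)=e^{-\pi t^2}$, and let $X(y,r')$ be the sum in (a). By Plancherel's theorem,
\[\iint\gamma(r'/R)\,\gamma(X/R)\,dy\,dr'
=R^2\iint\gamma(R\tau)\,\gamma\Big(R\sum_\nu\varsigma_\nu c_\nu\beta_\nu\Big)
\prod_\nu d\mathfrak m_{g_\nu,\tau}(\beta_\nu)\,d\tau,\]
the left side being integrated over the domain of $X$. Statement (a) makes this a unit for a large
unit $R$, and (b) makes it a unit for a small unit $R$. Conversely, if it is a unit for some unit $R$,
then both statements follow upon truncating the Gaussians at $\log(1/\eps)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:reduced}]
Represent $u$ by $F$. Denote its first variable by $s$, its second by $s'$ if $b=2$, and all the
remaining variables by $z$. Let $\bz$ consist of a box in $z$ together with a value of the parameters
of $F$. Let $W_{\bz,p,r}$ be the box difference of $F$ over $\bz$ and over $s\in\{p,p+r\}$.
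This is a number if $b=0$, and a function of $s'$ if $b=2$.

For all $\kappa,\kappa',\rho_\nu$ we have
\[\sum_{\nu}\varsigma_\nu\,\iota_b(\mu_\nu)\big[\iota_1(\rho_\nu+\lambda_\nu)-\iota_1(\rho_\nu)\big]u=0.\]
Represent the eight terms by instances that have the same $z$ and the same parameters of $F$, but have
independent constants in the positions $s$ and $s'$. By (U), their sum is degenerate on a large set,
with $\kappa,\kappa',\rho_\nu$ among the parameters. Take box differences in all the variables. Let $r$
be the side length in the first variable, which we may assume to be a unit, and put $a_\nu=\rho_\nu r$.
For $b=0$ the result is that
\begin{equation}\label{eight}
\sum_\nu\varsigma_\nu\mu_\nu\big[W_{\bz,p_\nu,a_\nu+\lambda_\nu r}-W_{\bz,\tilde p_\nu,a_\nu}\big]\in\cO
\end{equation}
for a large set of $(\bz,p,\tilde p,\kappa,\kappa',a,r)$. By Lemma~\ref{lem:onevar}, for a large set of
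$(\bz,p)$, the function $r\mapsto W_{\bz,p,r}$ is affine modulo $\cO$ on a large set.

For $b=2$ the result is statement (a) of Lemma~\ref{lem:plancherel} for the eight functions in
\eqref{eight}, with $c_\nu=\mu_\nu$. Let $\theta\mapsto\beta(\bz,p,r,\tau,\theta)$ be the nondecreasing
function that pushes Lebesgue measure on an interval $[0,|\Omega|]$ forward to
$\mathfrak m_{W_{\bz,p,r},\tau}$. By statement (b), \eqref{eight} holds on a large set with $W$ replaced by
$\beta$, where $\tau$ is common to the eight terms and each term has its own parameter $\theta$.
Retain only points whose fiber in the parameter $\theta$ of the first term is large. Since $\mu_1=1$,
the first measure then assigns unit mass to an interval with length in $\cO$ about the first value of $\beta$.
Lemma~\ref{lem:onevar} now shows the following. For a large set of $(\bz,p,\tau)$ there is an affine function
$\ell$ such that, for a large set of $r$, the measure $\mathfrak m_{W_{\bz,p,r},\tau}$ assigns unit mass to an
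interval with length in $\cO$ about $\ell(r)$.

Finally, let $\kappa\in\cO$. Any large subset of $\cO$ contains
$(r_1,r_2,r_3,r_4)=(a+\kappa r,\,a,\,a'+r,\,a')$ for a large set of $(a,a',r)$. Affine functions satisfy
$\ell(r_1)-\ell(r_2)-\kappa\ell(r_3)+\kappa\ell(r_4)=0$. If $b=0$, this relation therefore holds modulo $\cO$
for the numbers $W_{\bz,p,r_\nu}$. If $b=2$, we obtain statement (b), and hence statement (a), of
Lemma~\ref{lem:plancherel} for the four functions $W_{\bz,p,r_\nu}$ with $c=(1,1,\kappa,\kappa)$.
In either case this is so for a large set of $(\bz,p,a,a',r)$. Expand all differences, and let $z$ denote
one corner of $\bz$. The only terms that involve all of $r$, $z$, and (if $b=2$) $r'$ are
\[F(p+a+\kappa r,z)-\kappa F(p+a'+r,z)\quad\text{or}\quad
F(p+a+\kappa r,y_1+r',z)-F(p+a'+r,y_3+\kappa r',z).\]
So this expression is degenerate on a large set, and $\partial_\kappa u=0$.
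\end{proof}

\section{A functional (approximate) equation}\label{sec:equation}

Suppose that Proposition~\ref{prop:sublevel} is false. Then, with $\eps$ infinitesimal, $S(\xi,\eps)$ is
large. It has a large subset $E$ on which $s_N$ is a unit. Put $\zeta_j=\xi_j/\eps$, so that
\begin{equation}\label{equation}
\sum_j\zeta_j(\varphi_j(x))\,d\varphi_j(x)\in\cO^d\qquad\text{for }x\in E.
\end{equation}
To \emph{shrink} is to restrict the $\zeta_j$ to smaller domains $A_j$, and to replace $E$ by
$E\cap\bigcap_j\varphi_j^{-1}(A_j)$, in such a way that $E$ remains large. We shrink only finitely many times.
Let
\[ H=\eps^{1/(2T_1)},\]
where the integer $T_1$, to be chosen in \S\ref{sec:algebra}, depends only on $n$ and $N$.

\subsection{Negligible types}
A \emph{type} is a tuple of integers $\be=(e_0;e_1,\dots,e_l)$ with $l\ge0$, $e_0\ge0$, and $e_i\ge1$ for
$i\ge1$. Its \emph{length} is $l$ and its \emph{weight} is $|\be|=\sum_{i=0}^l e_i$. Write
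$e_P=\sum_{i\in P}e_i$, and $\be_\pi=(e_{P_0};e_{P_1},\dots)$ for a partition $\pi$.

\begin{definition}
A type $\be$ is \emph{negligible} if the function
$H^{e_0}\zeta_j\big(y+\sum_{b=1}^lH^{e_b}p_b\big)$ is null for every $j$, whenever $y$ depends only on
parameters, and the $p_b$ are $\cO$-valued functions of parameters and of disjoint nonempty sets of variables.
\end{definition}

Negligibility is preserved by shrinking, by permuting $e_1,\dots,e_l$, by increasing entries, and by appending
entries. We aim to make all types of weight $T_1$ negligible.

Given an integer $m\ge1$, call a point $x_0$ \emph{good} if $s_N(x_0)$ is a unit and
$\{\bb\in\cO^d:x_0+H^m\bb\in E\}$ contains a large set. A large subset of $E$ consists of good points.
For a good point $x_0$, and a type with $e_i\ge m$ for all $i\geq1$, define the form
\[F_{j,\be}(t;b)=H^{e_0}\zeta_j\Big(\varphi_j(x_0)+H^mb+\sum_{i=1}^lH^{e_i}t_i\Big).\]

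\begin{lemma}\label{lem:witness}
Suppose that after any shrinking, for every $j$ and every good $x_0$, the form $F_{j,\be}$ is degenerate on some
large set. Then $\be$ can be made negligible by shrinking.
\end{lemma}

\begin{proof}
Treat one index $j$ at a time. First shrink $A_j$ to the popular values of $\varphi_j$ on $E$. Letting $x_0$ vary,
we see from (U) that $H^{e_0}\zeta_j(y+\sum H^{e_i}t_i)$ is degenerate in $t$ on a large set $Z$ of $(y,t)$.
Shrink $A_j$ to a large set of points $y'$ for each of which $\{t:(y'-\sum H^{e_i}t_i,t)\in Z\}$ is large.

Now let $y$ and $p_b$ be as in the definition. Given any large set on which $y+\sum H^{e_b}p_b\in A_j$, we can
adjoin $u$ so that $(y-\sum H^{e_b}u_b,\,p+u)\in Z$. The first component depends only on parameters.
Fixing $u$ exhibits the required degeneracy.
\end{proof}

\subsection{Expansion of the equation}
Let $x_0$ be good, and let $\be$ have length $k$, with $e_i\ge m$ for $i\ge1$. Let $V_1,\dots,V_k$ be smooth
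vector fields with all derivatives in $\cO$. Put $v_i=V_i(x_0)$, and let $v_0\in\cO^d$. Define
\[x=x_*+\sum_{i=1}^k\big(\exp(H^{e_i}t_iV_i)x_*-x_*\big),\qquad x_*=x_0+H^m\bb .\]
Then $x\in E$ for a large set of $(t,\bb)$.

We expand in finite differences about $t=0$. Write
\[d\varphi_j(x)v_0=\sum_{Q\subset\{1,\dots,k\}}H^{e_Q}q_{j,Q},\]
where $q_{j,Q}$ depends only on $\bb$ and on the $t_i$ with $i\in Q$. For fixed $Q$, regard those $t_i$ as
parameters, and let $Q'=\{1,\dots,k\}\setminus Q$. Write in the same way
\[\varphi_j(x)=y_*+\sum_{\emptyset\ne P\subset Q'}H^{e_P}p_{j,P},\]
where $y_*$ depends only on parameters, and $p_{j,P}$ depends only on parameters and on the $t_i$ with $i\in P$.
With $c_{j,P}=D^{|P|}\varphi_j(x_0)[v_i:i\in P]$, Taylor's theorem gives
\begin{equation}\label{taylor}
q_{j,Q}-c_{j,Q\cup\{0\}}\,t_Q\in H^m\cO,\qquad p_{j,P}-c_{j,P}\,t_P\in H^m\cO .
\end{equation}

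\begin{lemma}\label{lem:expand}
Suppose that the type $(e_0+e_Q;e_P:P\in\cF)$ is negligible for every family $\cF$ of nonempty sets that has
union $Q'$ and is not a partition of $Q'$. Then, after adjoining parameters and passing to a large subset of any
given large set,
\[H^{e_0+e_Q}\zeta_j(\varphi_j(x))-\sum_{\pi:\,P_0=Q\cup\{0\}}F_{j,\be_\pi}[p_{j,P_1},p_{j,P_2},\dots]\]
is degenerate in $(t_i:i\in Q')$, for suitable instances.
\end{lemma}

\begin{proof}
Adjoin parameters $a_P\in[0,1]$. Put $s_P=a_P+p_{j,P}$, and define $b$ by
$\varphi_j(x_0)+H^mb=y_*-\sum H^{e_P}a_P$. Then $b$ depends only on parameters, and the first term in the lemma is
\[\Psi(s;b)=H^{e_0+e_Q}\zeta_j\Big(\varphi_j(x_0)+H^mb+\sum_PH^{e_P}s_P\Big).\]
The mapping to $(s,b)$ is nonsingular, because for fixed $(t,s)$ the gradient of $b$ with respect to $\bb$ is
$d\varphi_j(x_0)$ up to an error in $H\cO$.

By hypothesis and (P), we may pass to a large set $Y$ of $(s,b)$ on which $\Psi$ is degenerate in
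$(s_P:P\in\cF)$ for each of the families $\cF$ in the hypothesis. By (C), adjoin $s^0$ so that the box with opposite
corners $s,s^0$ lies in $Y$. Then $\Psi(s)=\sum_\cF\Delta_\cF\Psi$, summed over all families $\cF$. Here
$\Delta_\cF\Psi$ is the box difference in the coordinates in $\cF$, the others being set equal to those of $s^0$.

If $\cF$ does not cover $Q'$, this term omits some $t_i$. If $\cF$ covers $Q'$ and is not a partition, the term lies
in $\cO$. If $\cF$ is a partition of $Q'$, then $\Delta_\cF\Psi$ is $\Psi((s_P)_{P\in\cF},(s_P^0)_{P\notin\cF};b)$ plus
terms that omit a block. That function is an instance of the stated kind.
\end{proof}

\begin{lemma}\label{lem:long}
Let $\be$ have length $k\ge n-1$. If all types of length $<k$ and weight $\ge|\be|$ are negligible, then $\be$ can be
made negligible.
\end{lemma}

\begin{proof}
Fix $j$, take $m=1$, and let $x_0$ be good. Choose $v_0$ with $d\varphi_j(x_0)v_0$ a unit. Choose the $V_i$ so that every
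$V_i\varphi_j(x_0)$ is a unit, and so that each $\varphi_{j'}$ with $j'\ne j$ is annihilated identically by at least one $V_i$.

If $Q\neq\emptyset$, or if a family $\cF$ covering $Q'$ has a member that is not a singleton, then $\cF$ has a covering
subfamily with fewer than $k$ members. The associated type is therefore negligible. So Lemma~\ref{lem:expand} applies, and
every term is null except the one in which $\pi$ is the partition into singletons. For $j'\neq j$ that term is degenerate as
well, since some $p_{j',\{i\}}$ vanishes identically when $Q=\emptyset$.

By \eqref{equation}, $q_{j,\emptyset}F_{j,\be}[p_{j,\{1\}},\dots,p_{j,\{k\}}]$ is degenerate on a large set. Here
$q_{j,\emptyset}$ is a unit, and $t_i\mapsto p_{j,\{i\}}$ has derivative $c_{j,\{i\}}+H\cO$, with $c_{j,\{i\}}$ a unit.
Changing variables and using (U), we see that $F_{j,\be}$ is degenerate on a large set. Apply Lemma~\ref{lem:witness}.
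\end{proof}

\begin{lemma}\label{lem:jets}
Suppose that all types of weight $>T$ are negligible. Call $\be$ \emph{admissible} if $|\be|>T-m$ and $e_i\ge m$ for all $i\ge1$.
Let $x_0$ be good. The $\zeta_j$ can be restricted, with \eqref{equation} still holding for a large set of points
$x_0+H^m\bb$, so that all $F_{j,\be}$ with $\be$ admissible are pure. Their classes $\Xi_j(\be)$ satisfy
\begin{equation}\label{shift}
\iota_i(H)\,\Xi_j(\be)=\Xi_j(\be+\one_i),
\end{equation}
where $\one_i$ is the $i$-th coordinate vector. Moreover, if $\be$ has length $k$, then for all $v_0,\dots,v_k\in\cO^d$,
\begin{equation}\label{jets}
\sum_{j=1}^n\sum_\pi\ \prod_{P\in\pi}\iota_P(c_{j,P})\ \pi^*\Xi_j(\be_\pi)=0\qquad\text{in }\cG_k.
\end{equation}
Here $\pi$ runs over all partitions of $\{0,\dots,k\}$, and $\iota_P$ means $\iota_i$ for any $i\in P$.
\end{lemma}

\begin{proof}
If $|\be|>T$ then $F_{j,\be}$ is null, hence pure. The other admissible types are finite in number, and we treat one pair
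$(j,\be)$ at a time. First restrict $\zeta_j$ to those points $\varphi_j(x_0)+H^mb$ for which $b$ is a popular value of the
mapping induced by $\varphi_j$ on our large set of $\bb$.

Appending the entry $m$ to $\be$ produces a negligible type. So on a large set, $F=F_{j,\be}$ is degenerate when $b$ is regarded as
one more variable. By (C), $F(t;b)-F(t;b')$ is degenerate in $t$ on a large set. We also have the identity
\begin{equation}\label{absorb}
F(t;b)=F\big(t+u;\,b-\textstyle\sum_iH^{e_i-m}u_i\big).
\end{equation}
So Lemma~\ref{lem:pure}(a) provides a large set $Y$ on which $F$ is pure. Restrict $\zeta_j$ to the points at which the right side
of \eqref{absorb} is evaluated in $Y$ for a set of $u$ whose measure exceeds a small unit. The corresponding values of $b$ (at $t=0$)
form a large set. By \eqref{absorb} the restricted form is equivalent to $F|_Y$, and so is pure.

Identity \eqref{shift} is immediate from the definitions. For \eqref{jets}, take the $V_i$ to be the constant fields $v_i$.
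A covering family that is not a partition has a type of weight $\ge|\be|+m>T$, so Lemma~\ref{lem:expand} applies for all $j$ and $Q$.
By Lemma~\ref{lem:instance} we may make the instances fresh, and separate the error terms in \eqref{taylor}. Each error term raises
the weight by $m$, and so contributes a null function. Now pair \eqref{equation} with $H^{e_0}v_0$. It says that a sum of instances
representing the left side of \eqref{jets} is degenerate on a large set.
\end{proof}

\section{Conclusion of proof of Proposition~\ref{prop:sublevel}}\label{sec:algebra}

For integers $c\ge0$, let $M(c)=(c+n+1)N^n$.

\begin{lemma}\label{lem:algebra}
Let $T\ge c+n+M(c)$, and suppose that all types of weight $>T$ are negligible. Then any type with $|\be|\ge T-c$, and with
$e_b\ge M(c)$ for all $b\ge1$, can be made negligible.
\end{lemma}

\begin{proof}
Put $m=c+n+1$. Let $x_0$ be good, and apply Lemma~\ref{lem:jets}. For $0\le i\le n$ put $M_i=mN^{n-i}$, and let $\cE_i$ be the set
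of types with $|\be|\ge T-c-i$ and $e_b\ge M_i$ for all $b\ge1$. These types are admissible, $\cE_i\subset\cE_{i+1}$, and $\cE_i$ is
closed under $\be\mapsto\be_\pi$. By Lemma~\ref{lem:witness}, it is enough to show that $\Xi_j(\be)=0$ for all $j$ and all $\be\in\cE_0$.
Suppose otherwise.

\smallskip\noindent\emph{Step 1. Ranks.}
The \emph{rank} of a nonzero $u\in\cG_l$ is the largest cardinality of a set $D\subset\{0,\dots,l\}$ such that $u$ is not annihilated
by $\prod_{a<b,\ a,b\in D}I_{ab}$. The rank of $0$ is $0$. Rank is not increased by $\pi^*$, and the rank of an $R_l$-linear combination is
at most the largest rank of its terms. Let $r_i$ be the largest rank of any $\Xi_j(\be)$ with $\be\in\cE_i$.

Choose $\Xi_j(\be)$ of rank $r_i$, with $\be\in\cE_i$ of least length $l$. Suppose that $l+1\ge n-1$. Choose $v_0,\dots,v_l$ so that every
$d\varphi_j(x_0)v_a$ is a unit, while each other $d\varphi_{j'}(x_0)$ annihilates some $v_a$. Then \eqref{jets} expresses $\Xi_j(\be)$ as a
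combination of elements $\pi^*\Xi_{j'}(\be_\pi)$ with $\be_\pi$ shorter than $\be$. This is a contradiction. Thus
$1\le r_0\le\dots\le r_n\le n-2$, and we can fix $i<n$ with $r_i=r_{i+1}=r$.

For an equivalence relation $\sim$ on the indices, let $I(\sim)$ be the product of the ideals $I_{ab}$ over all inequivalent pairs.
Suppose that $\sim$ has $r$ classes, and that $a\sim b$. Considering $a$, $b$, and one index from each other class, we obtain
\begin{equation}\label{maximal}
I_{ab}\,I(\sim)\,\Xi_j(\be)=0\qquad\text{for all }j\text{ and all }\be\in\cE_{i+1}.
\end{equation}

\smallskip\noindent\emph{Step 2. Choice of a pattern.}
Let $u=\Xi_{j_0}(\be^\circ)$ have rank $r$, where $\be^\circ\in\cE_i$, and let $D$ realize its rank. Choose a maximal set of pairs, containing
all pairs from $D$, such that the product $I$ of the corresponding ideals satisfies $Iu\ne0$. By maximality and
Proposition~\ref{prop:reduced}, a pair $\{a,b\}$ lies outside this set if and only if $I_{ab}Iu=0$. Since $I_{ac}\subset I_{ab}+I_{bc}$,
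the latter condition is an equivalence relation $\sim$. It has exactly $r$ classes, and $I(\sim)u\neq0$.

Some entry of $\be^\circ$ is at least $M_i=NM_{i+1}$; when the length is $0$, this follows from the assumption on $T$. Split that entry into
$N$ entries, each at least $M_{i+1}$. This yields a type $\be\in\cE_{i+1}$, of some length $k$, with $|\be|\ge T-c-i$. Extend $\sim$ to
$\{0,\dots,k\}$ by keeping the $N$ pieces in one class. We call that class \emph{active}; it has $k_1\ge N$ elements. Define
\[\Theta_{j,\pi}=\pi^*\Xi_j(\be_\pi),\qquad \cN=\{u'\in\cG_k:I(\sim)u'=0\}.\]
If $\pi_0$ is the partition that reassembles the pieces, then $\Theta_{j_0,\pi_0}=\pi_0^*u$. By Proposition~\ref{prop:reduced} and
Lemma~\ref{lem:pi}(a), $\Theta_{j_0,\pi_0}\notin\cN$.

If a block of $\pi$ contains inequivalent indices $a,b$, then $I_{ab}\Theta_{j,\pi}=0$, and so $\Theta_{j,\pi}\in\cN$. The other partitions
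refine $\sim$. For these, \eqref{maximal} shows that $I_{ab}\Theta_{j,\pi}\subset\cN$ whenever $a\sim b$. Thus, modulo $\cN$, all the
$\iota_a$ with $a$ active act in the same way on the module generated by the $\Theta_{j,\pi}$. Denote this action by $\iota$.

\smallskip\noindent\emph{Step 3. Only the number of active blocks matters.}
Let $\pi$ refine $\sim$, and let $\pi'$ be obtained by moving an index $h\ne0$ from an active block $P_a\ne\{h\}$ to another active block $P_b$.
We claim that $\Theta_{j,\pi}-\Theta_{j,\pi'}\in\cN$.

The relation $\sim$ induces a relation $\sim'$ on the blocks, again with $r$ classes. One passes from $\be_\pi$ to $\be_{\pi'}$ by $e_h$ steps,
each of which goes from $\be'+\one_a$ to $\be'+\one_b$. Each $\be'$ has weight $|\be|-1\geq T-c-i-1$, and its entries other than the zeroth
are at least $M_{i+1}$. So $\be'\in\cE_{i+1}$. By \eqref{shift} and \eqref{maximal}, each $g\in I(\sim')$ satisfies
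$g\,\Xi_j(\be'+\one_a)=g\,\Xi_j(\be'+\one_b)$. Hence $g\,\Xi_j(\be_\pi)=g\,\Xi_j(\be_{\pi'})$. This element is annihilated by $I_{ab}$, so it has
the same image under $\pi^*$ and $\pi'^*$, by Lemma~\ref{lem:pi}(b).

Select an index other than $h$ in each block, and use these indices to regard $g$ as an element of $R_k$. Then $g$ annihilates
$\Theta_{j,\pi}-\Theta_{j,\pi'}$. These elements $g$ generate an ideal containing $I(\sim)$, so the claim follows.

Any two partitions of the active class into $q$ blocks are joined by such moves. To see this, move indices into the block of the smallest
active index until all other blocks are singletons. A singleton can then be exchanged, in two moves, with any other member of the big block.

\smallskip\noindent\emph{Step 4. A formal abelian relation.}
Among all $\pi$ such that some $\Theta_{j,\pi}\notin\cN$, choose one with the fewest inactive blocks. Let $\pi^\flat$ be the collection of its
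inactive blocks. By Step 3, for each $j$ and $1\le q\le k_1$, the partitions consisting of $\pi^\flat$ and $q$ active blocks all give the same
element $U_{j,q}=\Theta_{j,\pi}$ of $\cG_k/\cN$. These elements are not all zero. Choose $v$ with every $d\varphi_j(x_0)v$ a unit, and put
\[u_{j,q}=\prod_{P\in\pi^\flat}\iota_P\big(d\varphi_j(x_0)v\big)\,U_{j,q}.\]

Let $1\le p\le k_1$, and let $\rho$ consist of $\pi^\flat$ and $p$ active blocks. Write down \eqref{jets} for the type $\be_\rho$, using the vector
$v$ for each inactive block and arbitrary vectors $v_1,\dots,v_p$ for the active blocks. Then apply $\rho^*$. Any term in which a block of
$\pi^\flat$ is merged with another block lies in $\cN$, either because it mixes classes or because it has too few inactive blocks. What remains is
\[\sum_{j=1}^n\ \sum_{\pi}\ \iota\Big(\prod_{P\in\pi}D^{|P|}\varphi_j(x_0)[v_a:a\in P]\Big)\,u_{j,|\pi|}=0,\]
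with $\pi$ running over the partitions of $\{1,\dots,p\}$. By the formula of Fa\`a di Bruno, these equations say that the matrix
$\iota(J_{k_1}(x_0))$ annihilates the vector $(u_{j,q})$. Since $k_1\ge N$, the number $s_{k_1}(x_0)$ is a unit, and so $J_{k_1}(x_0)$ has a left
inverse with entries in $\cO$. Hence all $u_{j,q}$ vanish, and therefore so do all $U_{j,q}$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sublevel}]
Put $L_0=1$. For $0\le i\le n-2$ define $c_i=n(L_i-1)$ and $L_{i+1}=M(c_i)$. The sequence $L_i$ is increasing. Let
$T_1=\max_i\,(c_i+n+M(c_i))$. For each $T$ there are finitely many types of weight $T$, and if they are all negligible then so are all types of
larger weight. We show by downward induction that the types of weight $T$ can be made negligible for every $T\ge T_1$. By Lemma~\ref{lem:long} and
induction on the length, it suffices at each stage to treat types of length at most $n-2$.

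If $T$ is sufficiently large, such a type has an entry with $H^{e_b-1}\le\eps^{A+1}$. If $b=0$, then $H^{e_0}\zeta_j$ takes values in $\cO$, so the type
is negligible. If $b\ge1$, consider $\zeta_j(\varphi_j(x_0)+Hy+H^{e_b}t)$ for $t\in[0,1]$. It is independent of $t$ for all $y$ outside a set of measure
$O(\eps)$, since $\zeta_j$ is the restriction of a step function with at most $\eps^{-A}$ pieces. By Lemma~\ref{lem:witness} with $m=1$, the type
$(0;e_b)$ can be made negligible, and with it the given type. This starts the induction.

Now suppose that $T\ge T_1$ and that all types of weight $>T$ are negligible. Let $\be$ have weight $T$ and length $l\le n-2$. One of the $n-1$
intervals $[L_i,L_{i+1})$ contains none of $e_1,\dots,e_l$. Delete those entries $e_b$, $b\geq 1$, that are less than $L_i$. The resulting type has
weight at least $T-c_i$, and its entries other than the zeroth are at least $M(c_i)$. By Lemma~\ref{lem:algebra} it can be made negligible, and with it $\be$.

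In the end the type of length $0$ and weight $T_1$ is negligible. This means that $H^{T_1}\zeta_j=\eps^{-1/2}\xi_j$ takes values in $\cO$ on $A_j$, for
every $j$. But $\max_j|\xi_j\circ\varphi_j|\ge1$ on the nonempty set $E$. This contradiction completes the proof.
\end{proof}

\section{Conclusion of proof}

\begin{proposition}\label{prop:frequency}
There exist $c,C>0$ with the following property. Let $\lambda\ge1$. Suppose that each $\widehat{f_j}$ is supported where $|\xi|\le2\lambda$, and that
one of them is supported where $|\xi|\ge\lambda/2$. Then for all $\eta$ supported in $K$,
\[|\cT_\eta(\bff)|\le C\lambda^{-c}\norm{\eta}_{C^1}\prod_j\norm{f_j}_\infty .\]
\end{proposition}

\begin{proof}
Normalize all the norms to be $1$, and let $f_n$ be the distinguished function. If the assertion fails, then $|\cT_\eta(\bff)|$ is a unit with
$\eps=1/\lambda$ infinitesimal. By Bernstein's inequality we are in the situation of \S\ref{sec:reduction}, with $m=n$ and $\theta=\frac14$.

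Let $\psi(y)=\lambda\phi'(\lambda y)$, where $\phi\in C_0^\infty$ is fixed and $\widehat\phi$ has no zeros in $[-2,2]$. Then
$f_n=\psi(-\,\cdot)*\tilde f$ with $\norm{\tilde f}_\infty=O(1)$. Thus $\cT_\eta(\bff)=\int\tilde fF$ with $F=\psi*F_0$, and $\norm F_2$ is a unit.
By Proposition~\ref{prop:P} and Lemma~\ref{lem:lower}, $\cU_1(F;\lambda^{-1+\rho})$ is a unit for some real $\rho>0$. On the other hand,
$|\widehat\psi(\xi)|\lesssim|\xi|/\lambda$, so this quantity is $O(\lambda^{-2\rho}\norm{F_0}_2^2)$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By \eqref{preimage}, $\norm{f\circ\varphi_j}_{L^n(K)}\le C\norm f_{L^{p_0}}$ for sufficiently large $p_0$. H\"older's inequality then gives \eqref{trivial}.
If the gradients are pairwise independent, then the left side of \eqref{trivial} is controlled by the $L^1$ norms of any two of the functions and the
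$L^\infty$ norms of the others. Interpolation gives \eqref{trivial} with $p_0=n/2$.

Let $p>p_0$, and let $Q_k$, $k\ge0$, be inhomogeneous Littlewood--Paley projections. Interpolating between \eqref{trivial} and
Proposition~\ref{prop:frequency}, we obtain $\delta>0$ such that
\[|\cT_\eta(Q_{k_1}f_1,\dots,Q_{k_n}f_n)|\le C2^{-\delta\max_jk_j}\norm\eta_{C^1}\prod_j\norm{Q_{k_j}f_j}_{L^p}.\]
Since $\norm{Q_kf}_{L^p}\le C2^{-k\sigma}\norm f_{W^{p,\sigma}}$, summation over $k_1,\dots,k_n$ gives \eqref{main} whenever $-\delta/n<\sigma<0$.
\end{proof}

\section{A sublevel set inequality}

The theorem in turn removes the restrictions on the $\xi_j$ in Proposition~\ref{prop:sublevel}.

\begin{corollary}
Assume Hypothesis~\ref{hyp:main} or Hypothesis~\ref{hyp:finite}, and let $K\subset U$ be compact. There exist $c,C>0$ such that
$|S(\xi,\eps)|\le C\eps^c$ for all $\eps>0$ and all measurable functions $\xi_j:\R\to\R$.
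\end{corollary}

\begin{proof}
Decompose the set according to whether $\max_j|\xi_j\circ\varphi_j|\in[2^k,2^{k+1})$, and divide by $2^k$. It then suffices to treat the case in which
$|\xi_j|\le2$ and $\eps$ is small. Round the values of the $\xi_j$ to multiples of $\eps$, and let $A_{j,a}$ be the resulting level sets within a fixed
bounded interval. Then
\[|S(\xi,\eps)|\le\sum_a\cT_{\eta_a}(\one_{A_{1,a_1}},\dots,\one_{A_{n,a_n}}).\]
The sum extends over $O(\eps^{-n})$ tuples $a$ with $\max|a_j|\ge\frac12$. The cutoff $\eta_a$ takes values in $[0,1]$, has $C^1$ norm $O(1/\eps)$, and is
supported in the part of a fixed compact neighborhood of $K$ where $|\sum a_jd\varphi_j|\le C\eps$.

Replace each indicator function by its averages over the intervals of a grid of mesh $\eps^A$. We may take $\sigma>-1$ in \eqref{main}, and then the total
error is $O(\eps^{A|\sigma|-n-1})$, which is $O(\eps)$ for large $A$. Define independent random step functions, by letting the $j$-th one take the value $a$
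on a grid interval with probability equal to the density of $A_{j,a}$ there. The new sum is at most the expected measure of a sublevel set for these
step functions. Proposition~\ref{prop:sublevel} bounds it by $C\eps^c$.
\end{proof}

\end{document}
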